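# R-equivalence in homogeneous spaces of linear algebraic groups over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the computation of R-equivalence classes from connected linear algebraic groups to their homogeneous spaces $X=G/H$ over an arbitrary number field $k$. We obtain a bijection $X(k)/R\simeq H^1(k,S)$, where $S$ is the flasque torus attached to $X$. No arithmetic hypothesis is needed if $H$ is connected and solvable, or if the semisimple part of $G$ is simply connected and $H$ is commutative, adjoint, or absolutely almost simple. For general connected $H$ we assume that certain Sylow subgroups of finitely many decomposition groups are cyclic.

**Introduction.** Two $k$-points of a variety $X$ are *R-equivalent* if a chain of rational curves over $k$ joins them. Let $k$ be a number field. When $X$ is a torus, Colliot-Thélène and Sansuc [CTS1] proved that $X(k)/R\simeq H^1(k,S)$, where $S$ is the Néron–Severi torus of a smooth compactification. Thắng [Th, Theorem 4.12] obtained this description for a connected linear group $G$, and identified the kernel of $G(k)/R\to\prod_vG(k_v)/R$ with $\text{Ш}^1(k,S)$; see also [G1], [CT]. He assumed that $k$ is totally imaginary or that $G$ has no anisotropic factor of type ${}^{3,6}D_4$ or $E_6$. Both exceptions have since been removed (Theorem 1.2 below).

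For $X=G/H$ with $H$ connected, Colliot-Thélène and Kunyavskiĭ [CTK] showed that $S$ is flasque, and that $X(k)/R\to H^1(k,S)$ is surjective over "good" fields of cohomological dimension two; see also [P]. Injectivity requires rational curves joining different $G(k)$-orbits. The lack of an upper bound for $X(k)/R$ is pointed out in [W].

Our main result is Theorem 5.1. It has the following two consequences, over every number field.

**Theorem A.** *Let $H\subset G$ be connected linear $k$-groups and $X=G/H$. Let $L_0/k$ be a finite Galois extension over which the reductive parts of $G$ and $H$ are inner forms of split groups. For each prime $\ell$ dividing the order of the center of the simply connected covering of the semisimple part of $H$, assume that the decomposition groups of $L_0/k$ have cyclic Sylow $\ell$-subgroups. Then*
$$X(k)/R\simeq H^1(k,S).$$
*The same holds for every smooth compactification of $X$. The nonempty fibers of $X(k)/R\to\prod_vX(k_v)/R$ are the cosets of $\text{Ш}^1(k,S)$.*

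The hypothesis concerns only the places ramified in $L_0$. It is empty for solvable $H$, and $H=1$ is the case of groups.

**Theorem B.** *Let $G$ be a connected linear $k$-group with simply connected semisimple part. The conclusions of Theorem A hold for $X=G/H$, with $S$ as in Section 5, in each of the following cases.*

1. *$H$ is commutative, not necessarily connected.*
2. *$H$ is a product of Weil restrictions of absolutely almost simple groups.*
3. *$H$ is semisimple and becomes of inner type over a Galois extension which is tamely ramified above the primes dividing $|\pi_1(H)|$.*

*In cases 2 and 3 we have $X(k)/R\simeq G^{\rm tor}(k)/R$, where $G^{\rm tor}$ is the torus quotient of $G$.*

We first connect $H$-torsors by families coming from maximal tori of twisted forms of $H$. We then lift these families to curves on $X$ after a substitution $t=cs^d$. Several ideas are borrowed. Killing ramification by a rational substitution is familiar from conic bundles [Y]. The use of buildings for torsors over the line follows [G1] and [CGP]. Lemma 1.4 is a multinorm principle in the style of [DW]. The enlargement of a disconnected stabilizer is modeled on [B], and the treatment of boundary points on [F].

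The sections are as follows.

1. Some known facts on tori and simply connected groups.
2. Simply connected torsors over the line.
3. Some maximal tori over local fields.
4. An equivalence relation for torsors.
5. The main theorem and applications.
6. Remarks and a conjecture.

*Notation.* Throughout, $k$ is a number field, and $\Gamma_K$ is the absolute Galois group of a field $K$. An *induced* torus is a product of tori $R_{L/k}\mathbf G_m$. The cocharacter lattice of a torus $T$ is $X_*T$. We write $N_\sigma\lambda=0$ to say that the orbit of $\lambda$ under $\sigma$ has sum zero.

For a linear group $H$, we write $H^{\rm red}$ for its quotient by the unipotent radical, and $H^{\rm ss}$ for the derived group of $(H^{\rm red})^\circ$. The simply connected covering of $H^{\rm ss}$ is $\tilde H$, and $H_\xi$ is the twist of $H$ by $\xi\in H^1(k,H)$. A connected reductive group is *inner over $L$* if over $L$ it is an inner form of a split group. For such a group, with maximal torus $T$, let $W$ be the Weyl group and $Q^\vee$ the coroot lattice, and put
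$$M=X_*T/Q^\vee,\qquad \Omega=X_*T^{\rm ad}/Q^\vee .$$
These Galois modules depend neither on $T$ nor on the inner form. A subscript $\ell$ denotes the $\ell$-primary part.

## 1. Some known facts on tori and simply connected groups

**1.1. Theorem.** ([CTS1], [CTS2]) *Let $Z$ be a $k$-group of multiplicative type, split by a Galois extension $L_0$. There is an exact sequence*
$$1\to Z\to S\to P\to 1 \tag{1}$$
*with $S$ a flasque torus and $P$ an induced torus, both split by $L_0$. Any flasque torus $S$ has the following properties.*

- *$H^1(K,X_*S)=0$ for every extension $K/k$.*
- *$H^1(K,S)=0$ if a cyclic extension of $K$ splits $S$.*
- *An $S$-torsor over a dense open subset of a smooth variety extends to the whole variety.*
- *An $S$-torsor over an open subset of $\mathbf P^1_k$ has isomorphic fibers at all $k$-points.*

Put
$$RH^1(k,Z)=\ker\big(H^1(k,Z)\to H^1(k,S)\big)=\partial P(k).$$
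This is the set of differences of two $k$-fibers of $Z$-torsors over open subsets of the line. So it does not depend on (1) and is functorial in $Z$. It is preserved by corestriction. If $Z$ is a torus, it contains $\chi\cup a$ for all $\chi\in H^1(k,X_*Z)$ and $a\in k^*$.

Since $H^1(\mathbf R,S)=0$ and $P$ has weak approximation,
$$RH^1(k,Z)\to\prod_{v\ \rm real}H^1(k_v,Z)\quad\text{is surjective.} \tag{2}$$
We denote the kernel of (2) by $R^+(Z)$.

**1.2. Theorem.** *If $G$ is a simply connected semisimple $k$-group, then $G(k)/R=1$.*

See [Th, Theorem 4.12] and [ChT] for groups without anisotropic factors of type $E_6$. For that type, the Margulis–Platonov conjecture, proved in the preprint [O], says that $G(k)$ has no proper noncentral normal subgroup. The R-class of $1$ is a noncentral normal subgroup, so the assertion follows. This is our only use of [O].

**1.3.** We use freely the Hasse principle for simply connected groups, real approximation for connected linear groups [PR], and the following facts.

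a) (Tate–Nakayama duality [Ta], [K].) For a torus $T$ over a $p$-adic field $F$, the group $H^1(F,T)$ is the torsion subgroup of $(X_*T)_{\Gamma_F}$. If $T$ is maximal in a semisimple group $H$ and $\mu=\ker(\tilde H\to H)$, then $H^2(F,\mu)=M_{\Gamma_F}$. Corestrictions and the coboundary $H^1(F,T)\to H^2(F,\mu)$ become the natural projections. Over a number field $K$, a finitely supported family of local classes comes from $H^1(K,T)$ if its sum in $(X_*T)_{\Gamma_K}$ is zero.

b) Let $H$ be connected reductive over a $p$-adic field $F$. A maximal torus $T$ is *elliptic* if $T^{\rm ad}$ is anisotropic. Such tori exist. Suppose an action of $\Gamma_F$ on the root system lifts the action on the Dynkin diagram and fixes no nonzero vector. Then it is the action attached to an elliptic maximal torus of $H$ ([G2] for the quasi-split form, [K, §10] for its inner forms). Over $\mathbf R$, the map $H^1(\mathbf R,T)\to H^1(\mathbf R,H)$ is surjective for a fundamental maximal torus $T$ [K, §10].

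c) Let $H$ be connected reductive over $k$, inner over a Galois extension $L_0$. There is a maximal $k$-torus $T$ with prescribed conjugacy classes at finitely many places which is moreover *generic*. This means that ${\rm Gal}(E/L_0)=W$, where $E$ is the splitting field of $T$ over $L_0$. One uses weak approximation for the variety of tori, and prescribes every conjugacy class of $W$ as a Frobenius class at an additional split place [PrR].

d) If a $k$-torus $T$ is anisotropic at a finite place $v$, then $H^2(k_v,T)=0$ and $\text{Ш}^2(k,T)=0$ [PR, §6.3].

e) Let $K'/K$ be a Galois extension of number fields. Take elements $\rho_i$ of decomposition groups above finitely many distinct unramified finite places of $K$, with trivial product in ${\rm Gal}(K'/K)^{\rm ab}$. By class field theory, some totally positive $b\in K^*$ has norm residue symbols $\rho_i$ at these places and is a local norm from $K'$ at all others.

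**1.4. Lemma.** *Let $L_0/L$ be a Galois extension of number fields, and let $L'/L$ be a finite extension linearly disjoint from it. If $a\in L^*$ is everywhere a local norm from $L_0$, then $a=N_{L'/L}(b)\,N_{L_0/L}(c)$ with $b$ totally positive.*

*Proof.* Let $T$ be the norm one torus of $L_0/L$. Then $a$ defines a class in $\text{Ш}^1(L,T)$. The corestriction $\text{Ш}^1(L',T)\to\text{Ш}^1(L,T)$ is dual to the restriction $\text{Ш}^2(L,\hat T)\to\text{Ш}^2(L',\hat T)$. The latter is an inclusion of subgroups of $H^2({\rm Gal}(L_0/L),\hat T)$, so the former is surjective. We obtain $b$ and $c$, with $b$ everywhere a local norm from $L'L_0$. Multiplying $b$ by a global norm from $L'L_0$ makes it totally positive. ∎

## 2. Simply connected torsors over the line

**2.1. Proposition.** *Let $G$ be a simply connected semisimple $k$-group, and $\mathcal E$ a $G$-torsor over an open subset $U\subset\mathbf P^1_k$ containing $0$ and $\infty$. Assume that $\mathcal E_0(k)\neq\emptyset$, and that $\mathcal E_t(k_v)\ne\emptyset$ for all real $v$ and all positive $t\in U(k_v)$. Then there are positive integers $c,d$ such that the pullback of $\mathcal E$ by $t=cs^d$ is trivial on an open set containing $0$ and $\infty$.*

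We begin with a local statement.

**2.2. Lemma.** *Let $G$ be a simply connected semisimple group over a field $K$ of characteristic zero, and $\mathcal E$ a $G$-torsor over $K((u))$. There is a variety $Y$ of parabolic subgroups of a fixed type in a connected reductive $K$-group with the following property. For every finite extension $K'/K$, the torsor $\mathcal E$ extends over $K'[[u]]$ if and only if $Y(K')\ne\emptyset$.*

*Proof.* By products and Weil restriction we may assume that $G$ is absolutely almost simple. Let $\breve K=\bar K\otimes_KK((u))$, with valuation ring $\breve O$. By Steinberg's theorem $\mathcal E$ is trivial over $\breve K$. So it is given by a cocycle $z:\Gamma_K\to G(\breve K)$.

We use the building of $G(\breve K)$ and unramified descent [Ti, §§2.6, 3.5]. Let $o$ be the vertex with stabilizer $G(\breve O)$. Let $\Gamma_K$ act by $\gamma*y=z_\gamma\gamma(y)$; this is the action attached to the twisted group $G_z$. Since $G$ is simply connected, $G(\breve K)$ preserves types. Hence the twisted action preserves the type of $o$. A vertex $go$ is fixed by $\Gamma_{K'}$ exactly when $g^{-1}z_\gamma\gamma(g)\in G(\breve O)$ for all $\gamma\in\Gamma_{K'}$. Thus $\mathcal E$ extends over $K'[[u]]$ exactly when $\Gamma_{K'}$ fixes a vertex of the type of $o$.

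Choose a $\Gamma_K$-stable simplex $f$. The simplices containing $f$ correspond equivariantly to the parabolic subgroups of a connected reductive $K$-group. Consider those spanned by $f$ and a vertex of the type of $o$. They form one Galois-stable conjugacy class, which defines $Y$. A point of $Y(K')$ gives a fixed vertex of the required type.

Conversely, suppose there is such a fixed vertex. It lies in a maximal $\Gamma_{K'}$-stable simplex. These maximal simplices are all conjugate under $G_z(K'((u)))$, so each has a vertex of the type of $o$, necessarily fixed. Taking one that contains $f$ gives a point of $Y(K')$. ∎

*Proof of Proposition 2.1.* Let $\theta$ be a closed point outside $U$. Put $K=k(\theta)$ and $u=t-\theta$, and let $Y$ be given by Lemma 2.2.

Let $w$ be a real place of $K$ at which $\theta>0$. Consider the union of the fields $K''((u))$, for $K''\subset K_w$ finite over $K$. It has virtual cohomological dimension one and two orderings, given by the two sides of $\theta$. By the hypothesis and the Tarski–Seidenberg principle, $\mathcal E$ has points over both real closures. Over such a field, a torsor under a connected linear group is trivial if it is trivial over all real closures [Sch]. So $\mathcal E$ is trivial over some $K''((u))$, and $Y(K_w)\neq\emptyset$.

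The reductive group defining $Y$ is quasi-split at all finite places outside a finite set $\Sigma_\theta$. At $w\in\Sigma_\theta$, it becomes quasi-split over every extension of $K_w$ of degree divisible by a suitable integer $n$. Indeed, its inner class lies in the coinvariants of a finite module, and restriction to such an extension is zero.

Choose a positive integer $c$ with $w(\theta/c)\ne0$ for all $\theta$ and all $w\in\Sigma_\theta$. Choose $d$ even and divisible by all the numbers $n\,w(\theta/c)$. Let $K'=K(s_0)$, where $cs_0^d=\theta$. Above $\Sigma_\theta$, the ramification indices of $K'/K$ are divisible by $n$. At each real place of $K'$ we have $\theta>0$. Hence $Y$ has points over all completions of $K'$. By the Hasse principle for projective homogeneous varieties [H], $Y(K')\ne\emptyset$.

The substitution is étale at each such $s_0$. By Lemma 2.2 and gluing, the pullback of $\mathcal E$ extends to $\mathbf P^1$. In characteristic zero, every $G$-torsor over the affine line is constant [RR]. So the extended torsor is constant over $\mathbf P^1\setminus\{1\}$, and its fiber at $0$ is trivial. ∎

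## 3. Some maximal tori over local fields

Let $F$ be a finite extension of $\mathbf Q_p$. Let $H$ be a connected reductive $F$-group, inner over a Galois extension $F_0/F$ with group $D$. Fix a prime $\ell$. Given a maximal torus $T$ and $\sigma\in\Gamma_F$, call $m\in\Omega$ *good* if it is the class of some $\lambda\in X_*T^{\rm ad}$ with $N_\sigma\lambda=0$.

**3.1. Proposition.** *In each of the cases below there are an elliptic maximal torus $T\subset H$, a pro-$\ell$ element $\sigma\in\Gamma_F$, and a normal subgroup $J\subset D$ of order prime to $\ell$, such that every element of $\Omega_\ell^J$ is good.*

a) *The Sylow $\ell$-subgroups of $D$ are cyclic. Here the image of $\sigma$ may be taken to generate one of them.*

b) *$\ell\ne p$.*

c) *$\ell\ne p$ and $F_0/F$ is unramified. Here we may take $J=1$, and prescribe any element of $\ell$-power order as the image of $\sigma$ in $D$.*

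For a finite extension $K/F$, the *return elements* of $\sigma$ are the elements $g^{-1}\sigma^ng\in\Gamma_K$, where $g\in\Gamma_F$ and $n$ is the length of the $\sigma$-orbit of $g\Gamma_K$.

**3.2. Lemma.** *In each case, $\sigma$ and $J$ can be chosen with the following property. Every field $K$ between $F$ and $F_0^J$ has a tower $K=E_0\subset E_1\subset\cdots$, with $[E_r:K]=\ell^r$, such that each return element is transitive on the $K$-embeddings of each $E_r$. If $\ell=2$, all return elements generate the same normal subgroup of ${\rm Gal}(F_0^J/K)$.*

*Proof.* b) Let $J$ be the normal $\ell$-complement of the inertia subgroup of $D$. Let $\sigma$ generate a Sylow $\ell$-subgroup of the inertia group of $F$. Each return element generates a Sylow $\ell$-subgroup of the inertia group of $K$. Take $E_r=K(\pi_K^{1/\ell^r})$, with $\pi_K$ a uniformizer.

c) Let $\pi$ be a uniformizer of $F$. In a Sylow $\ell$-subgroup of $\Gamma_F$ choose $\sigma$ with the prescribed image. Multiplying by an inertia element, we may assume that $\sigma$ moves the $\ell$-th roots of $\pi$. Let $j\in\mathbf Z_\ell$ be the image of $\sigma$ in the unramified quotient $\hat{\mathbf Z}$.

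If ${\rm ord}_\ell\,j\le{\rm ord}_\ell[K:F]$, take the unramified tower. Otherwise $\ell\mid j$, and the return elements are conjugates of $\sigma$. Then $\sigma$ acts on the $\ell^r$-th roots of $\pi$ by an affine map $z\mapsto az+b$ of $\mathbf Z/\ell^r$. Here $b$ is a unit, $a\equiv1 \bmod \ell$, and $a\equiv 1\bmod 4$ if $\ell=2$. Such a map is a full cycle. Take $E_r=K(\pi^{1/\ell^r})$.

a) Let $J$ be the largest normal subgroup of $D$ of order prime to $\ell$. The Fitting subgroup of the solvable group $D/J$ is a cyclic $\ell$-group containing its own centralizer. Hence $D/J=\langle\rho\rangle\rtimes\Phi$, where $\rho$ has order $\ell^s$ and $\Phi$ acts through a faithful character $\psi:\Phi\to\mathbf F_\ell^*\subset\mathbf Z_\ell^*$.

Let $F'$ be the fixed field of $\rho$. For $0\le i\le s$, let $K_i$ be the fixed field of $\langle\rho^{\ell^i}\rangle\Phi$. Up to conjugacy, $K=K_iF''$ with $F''\subset F'$. So it suffices to continue the tower $K_i$ indefinitely, with $[K_i:F]=\ell^i$ and $\sigma$ transitive on the $F$-embeddings of every $K_i$. We can then put $E_r=K_{i+r}F''$.

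Let $\sigma\in\Gamma_{F'}$ be a pro-$\ell$ lift of a generator of $\langle\rho\rangle$. Let $a\in F'^*/F'^{*\ell}$ correspond to it under reciprocity, and let $a_\psi$ be the $\psi$-component of $a$. If $s=0$, choose $\sigma$ with $a\ne1$. Put $K_i'=K_iF'$. When $\sigma$ is transitive on the embeddings of $K_i$, the transfer formula shows that $\sigma^{\ell^i}$ corresponds to the image of $a$ in $K_i'^*/K_i'^{*\ell}$.

Suppose $a_\psi$ is nontrivial in this last group. Choose a $\Phi$-equivariant character $K_i'^*\to\mathbf F_\ell(\psi)$ which is nonzero on $a$. It defines an extension $K'_{i+1}$, Galois over $K_i$ with group $\mathbf Z/\ell\rtimes\Phi$. The fixed field of a complement is the required $K_{i+1}$. It remains to ensure that $a_\psi$ never becomes an $\ell$-th power.

Let $\ell$ be odd. At every step, including those with $i<s$, the element $a_\psi$ is not a norm from $K'_{i+1}$ to $K'_i$. If it acquired an $\ell$-th root in $K'_{i+1}$, it would be the norm of that root. So it does not.

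Let $\ell=2$, so that $\Phi=1$. If $s>0$, choose $a$ outside the norm group of $K_1/F$ and outside the kernel of $F^*/F^{*2}\to K_s^*/K_s^{*2}$. This kernel has order two. Both subgroups are therefore proper, and such an $a$ exists. At each later step at least two quadratic characters are nontrivial on $a$. Choose one which does not define $K_i(\sqrt a)$.

The last assertion holds in a) and c) because $D/J$ is then abelian. In b) the subgroup in question is the inertia group. ∎

*Proof of Proposition 3.1.* By 1.3 b), it suffices to construct a suitable Galois action on the root system. We may assume that $\Gamma_F$ permutes the irreducible components transitively. Fix a component $x$, with field of definition $L$, coweight lattice $\Lambda_x$ and fundamental group $\Omega_x$. Put $K=L\cap F_0^J$. Then $[L:K]$ is prime to $\ell$.

If $\Omega_\ell^J=0$, any elliptic torus will do, so assume $\Omega_\ell^J\neq0$. A nontrivial diagram automorphism of order prime to $\ell$ fixes no nonzero element of $\Omega_{x,\ell}$. So the stabilizer of $x$ in $J$ acts trivially on the diagram of $x$. The action of $\Gamma_L$ on that diagram therefore extends to $\Gamma_K$, through ${\rm Gal}(F_0^J/K)$, and $\Omega^J={\rm Ind}_{\Gamma_K}^{\Gamma_F}\Omega_x$.

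Take the tower of Lemma 3.2. All return elements $\tau\in\Gamma_K$ act alike on the diagram of $x$. They act trivially if $\ell$ is odd or $x$ is trialitarian. We construct:

- an action of $\Gamma_L$ on the root system $x$, lifting the diagram action and fixing no nonzero vector;
- a $\Gamma_K$-lattice $\Lambda'$ in which no $\tau$ fixes a nonzero vector;
- a $\Gamma_L$-map $\Lambda'\to\Lambda_x$ inducing a $\Gamma_K$-equivariant surjection $\Lambda'\to\Omega_{x,\ell}$.

This suffices. Indeed, $\sigma$ fixes no nonzero vector of ${\rm Ind}_{\Gamma_K}^{\Gamma_F}\Lambda'$, so all its orbits there have sum zero. This lattice maps to $X_*T^{\rm ad}={\rm Ind}_{\Gamma_L}^{\Gamma_F}\Lambda_x$, and its image in $\Omega$ is $\Omega^J_\ell$.

In the first three cases below, $\Omega_x$ is an $\ell$-group. We define the action on all of $\Gamma_K$ and take $\Lambda'=\Lambda_x$. The first requirement then follows from the second, since a pro-$\ell$ element of $\Gamma_K$ has a conjugate in $\Gamma_L$.

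*Types $B$, $C$, $E_7$ and trialitarian $D_4$.* Here $\ell=2$ and $-1\in W$. Multiply the diagram action by the quadratic character of $E_1/K$. Then $\tau$ acts as $-1$.

*Other types $D_n$.* Here $\ell=2$. We act by signed permutations, and the product of the signs must be the character $\epsilon$ giving the diagram action. If $\epsilon(\tau)=(-1)^n$, act on the first $n-1$ coordinates by the character of $E_1$. Otherwise act on $\pm e_1,\pm e_2$ as on the four embeddings of $E_2$, paired by their restrictions to $E_1$, and on the next $n-3$ coordinates by the character of $E_1$. In both cases $\epsilon$ determines the character on the last coordinate, and its value at $\tau$ is $-1$.

*Type $E_6$.* Here $\ell=3$. Embed $S_3$ diagonally in the Weyl group of a subsystem $3A_2$. Act through $S_3\times\{\pm1\}$, using the embeddings of $E_1$ and the diagram character. Then $\tau$ rotates each of the three planes.

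*Type $A_{n-1}$.* Write $n=\ell^rn'$ with $\ell\nmid n'$, and let $\epsilon$ be the diagram character. If $\epsilon(\tau)=-1$, act by the scalar $\epsilon$ and take $\Lambda'=n'\Lambda_x$.

If $\epsilon(\tau)=1$, let $\Lambda'$ be the coweight lattice of $A_{\ell^r-1}$, with the permutation action given by $E_r$, multiplied by $\epsilon$. Let $E'$ be a field of degree $n'$ over $L$ if $\epsilon=1$, and let $E'=L^{n'}$ otherwise. Let $\Gamma_L$ act on $\Lambda_x$ by the permutation action given by $E_r\otimes_KE'$, multiplied by $\epsilon$. Regard coweights as vectors with sum zero, and map $\Lambda'\to\Lambda_x$ by repeating each coordinate $n'$ times.

Only the first requirement needs checking. It is clear if $\epsilon=1$, since $E_r\otimes_KE'$ is a field. If $\epsilon\ne1$, a nonzero fixed vector would make $\epsilon$ trivial over $E_rL$. For odd $\ell$ this is impossible, as $\epsilon$ is nontrivial over $L$ and $[E_rL:L]$ is odd. For $\ell=2$ it would place the quadratic field of $\epsilon$ inside $E_r$, contradicting the transitivity of $\tau$. ∎

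## 4. An equivalence relation for torsors

Let $\mathcal O\subset\mathbf Q(t)$ be the ring of functions without poles on the real segment $[0,\infty]$. For a number field $K$, the ring $\mathcal O_K=\mathcal O\otimes K$ is a localization of $K[1/(1+t)]$, hence principal.

For a linear $k$-group $H$, let $\approx$ be the equivalence relation on $H^1(k,H)$ generated by $\mathcal E_0\approx\mathcal E_\infty$, where $\mathcal E$ runs over the $H$-torsors over $\mathcal O_k$. At each real place, the class of $\mathcal E_t$ is constant on $[0,\infty]$. The relation is compatible with twisting, products and Weil restriction.

**4.1. Lemma.** 1) *If $P$ is an induced torus and $p\in P(k)$ is totally positive, there is $f\in P(\mathcal O_k)$ with $f(0)=1$ and $f(\infty)=p$.*

2) *If $Z$ is of multiplicative type and $\gamma\in R^+(Z)$, then $\gamma\approx0$.*

*Proof.* 1) For a component $a\in L^*$ of $p$, take $(1+bt+at^2)/(1+t)^2$. Choose $b\in L$ totally positive, and outside the curve $\{-t^{-1}-at: t>0\}$ at each complex place.

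2) Write $\gamma=\partial p$ as in (1). At every real place, $p$ comes from $S(k_v)$. By real approximation for $S$ we may take $p$ totally positive. Pull back $S\to P$ by $f$. ∎

Let $T\subset H_\xi$ be a torus and $\theta\in R^+(T)$. We denote by $\xi+\theta$ the class in $H^1(k,H)$ corresponding to the image of $\theta$ under the twisting bijection. By the lemma, $\xi\approx\xi+\theta$.

We now consider groups $H=H^{\rm ss}Z$, where $Z$ is central and of multiplicative type, possibly disconnected. Put
$$H^{\rm mult}=H/H^{\rm ss},\qquad n_1=|\ker(\tilde H\to H^{\rm ss})|,\qquad n_2=|Z\cap H^{\rm ss}|.$$
Our hypothesis is the following.

**(C)** *There is a finite Galois extension $L_0/k$ which splits $Z$, over which $H^{\rm ss}$ is inner, and whose decomposition group at $v$ has cyclic Sylow $\ell$-subgroups in each of two cases: when $\ell\mid n_2$; and when $\ell\mid n_1$ and $v\mid\ell$.*

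Call a group *admissible* if it is a product of Weil restrictions of groups satisfying (C) over finite extensions of $k$. Admissible groups are again of the form $H^{\rm ss}Z$. They remain admissible after inner twisting and after finite extension of $k$.

**4.2. Theorem.** *Let $H=H^{\rm ss}Z$, and let $S$ be given by (1) for $H^{\rm mult}$.*

1) *Every element of $H^1(k,S)$ comes from a class in $H^1(k,H)$ which is trivial at the real places.*

2) *Let $H$ be admissible. If $\xi,\eta\in H^1(k,H)$ agree at the real places and have the same image in $H^1(k,S)$, then $\xi\approx\eta$.*

We treat semisimple groups first, and then the torus quotient.

Let $H$ be semisimple and inner over $L_0$. Let $\mu=\ker(\tilde H\to H)$, with coboundary map $\delta$. Over $L_0$, the group $\mu$ is a product of groups $\mu_n$. By the Brauer–Hasse–Noether theorem, the classes in $H^2(L_0,\mu)$ which are trivial at infinity are the finite sums $\sum m_w[w]$ over finite places, with $m_w\in M$ and $\sum m_w=0$.

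**4.3. Lemma.** *Let $T$ be a $k$-torus split by a Galois extension $E$, and let $\sigma\in{\rm Gal}(E/k)$ have fixed field $K$. Let $w_i$ be finitely many distinct finite places of $E$ fixed by $\sigma$. Let $\lambda_i\in X_*T$ satisfy $N_\sigma\lambda_i=0$ and $\sum\lambda_i=0$.*

*There is $\theta_K\in H^1(K,T)$ with invariant $\lambda_i$ at $w_i$ and $0$ elsewhere. The class $\theta={\rm cor}_{K/k}\theta_K$ lies in $R^+(T)$ and is killed by the order of $\sigma$. If $T$ is maximal in a semisimple group as above and $E\supset L_0$, then*
$$\delta\theta={\rm cor}_{L_0/k}\sum_i m_i[w_i|_{L_0}],$$
*where $m_i\in M$ is the class of $\lambda_i$.*

*Proof.* Existence follows from 1.3 a). Since $E/K$ is cyclic, $H^1(K,T)=RH^1(K,T)$, which gives the assertions on $\theta$. The classes $\delta\theta_K$ and ${\rm cor}_{E/K}\sum m_i[w_i]$ have the same local invariants. They are equal, because $\text{Ш}^2(K,\mu)$ is dual to $\text{Ш}^1(K,\hat\mu)$, which vanishes for a module split by a cyclic extension. ∎

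**4.4. Proposition.** *Let $H$ be semisimple and satisfy (C). If $\xi,\eta\in H^1(k,H)$ agree at the real places, then $\xi\approx\eta$.*

*Proof.* The class $\delta\eta-\delta\xi$ is trivial at the real places. It is a corestriction from any totally imaginary finite extension of $L_0$, since the obstruction lies in $H^3$ of a finite module and is detected at the real places. Thus
$$\delta\eta-\delta\xi={\rm cor}_{L_0/k}\,b,\qquad b=\sum m_w[w].$$
We reduce $b$ to zero by repeatedly replacing $\xi$ with $\xi+\theta$. Call $w$ *split* if it lies over a place of $k$ which splits completely in $L_0$.

*Step 1. We make $b$ supported at split places.* Consider the $\ell$-part $m$ of a coefficient $m_w$, where $\ell\mid n_1$. Apply Proposition 3.1 to $H_\xi$ at $w$. Use a) if $w\mid\ell$, use c) with trivial image if $w\nmid\ell$ is unramified, and use b) otherwise.

For $g\in J$ and $u$ split, the element $(g-1)(m[w]-m[u])$ has zero corestriction. After changing $b$ at split places, we may therefore replace $m$ by its average over $J$. Now $m$ is good.

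Globalize the local torus by 1.3 c), with splitting field $E\supset L_0$. Let $\lambda$ represent $m$, with $N_\sigma\lambda=0$. By Chebotarev's theorem, choose a new unramified place $u\nmid\ell$ of $E$ with Frobenius element $\sigma$. Lemma 4.3, with $\lambda$ above $w$ and $-\lambda$ at $u$, moves $m$ from $w$ to $u|_{L_0}$. In case c), this new place is split. In the other cases we repeat the operation at the new place, using c).

*Step 2.* Choose a generic maximal torus $T\subset H_\xi$ which, below the support of $b$, is unramified with Frobenius acting as a Coxeter element. Such local tori are elliptic, so they exist by 1.3 b). Fix a Coxeter element $\sigma\in W$. Its conjugacy class is stable under diagram automorphisms. So above each $w$ in the support there is a place of $E$ fixed by $\sigma$.

Lift the $m_w$ to cocharacters with sum zero. As $\sigma$ fixes no nonzero vector, Lemma 4.3 applies and reduces $b$ to zero.

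*Step 3.* Now $\delta\xi=\delta\eta$. By twisting, assume that $\xi$ is trivial. Then $\eta$ lifts to $H^1(k,\tilde H)$. By (2) for $\mu$, we can choose a lift which is trivial at the real places. It is trivial by the Hasse principle. ∎

Next let $H$ be connected reductive and inner over a Galois extension $L_0$, and put $C=H/H^{\rm ss}$. Bars denote images in $H^1(k,C)$ or in $X_*C$. Let $B\subset H^1(k,C)$ be the set of $\gamma$ such that, for every $\xi\in H^1(k,H)$, there is $\eta\approx\xi$ with $\bar\eta=\bar\xi+\gamma$. It is a submonoid of a torsion group, hence a subgroup.

For a prime $\ell$, let $\Sigma_\ell$ be the set of finite places of $k$ which divide $\ell$ or ramify in $L_0$.

**4.5. Lemma.** *Let $k\subset L\subset L_0$, with $\Delta={\rm Gal}(L_0/L)$ an $\ell$-group, and let $\chi\in H^1(\Delta,X_*C)$. Let $a\in L^*$ be a local norm from $L_0$ at the infinite places and above $\Sigma_\ell$. Then ${\rm cor}_{L/k}(\chi\cup a)\in B$.*

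*Proof.* Let $w_i$ be the places of $L$ where $a$ is not a local norm. Extend them to $L_0$, and let $\rho_i\in\Delta$ be the norm residue symbols of $a$.

We may assume that the $w_i$ lie over distinct places of $k$. Indeed, choose places $w_i'$ with Frobenius $\rho_i$ over distinct new places of $k$. By 1.3 e), take $a_i$ with symbols $\rho_i$ at $w_i$ and $\rho_i^{-1}$ at $w'_i$. Each $a_i$, and also $a/\prod a_i$, then has the desired form.

Fix $\xi$. By 3.1 c) and 1.3 c), there is a generic maximal torus $T\subset H_\xi$, with splitting field $E\supset L_0$, with the following property. Each $\rho_i$ has a lift $\sigma_i\in{\rm Gal}(E/L)$ which fixes a place above $w_i$, and for which all of $\Omega_\ell$ is good. We show that $\chi\cup a$ comes from $R^+(T_L)$, which proves the lemma.

*Step 1. Lifting $\chi$.* Represent $\chi$ by a cocycle on $\Delta$ divisible by the prime-to-$\ell$ part of $|\Omega|$. Consider the group
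$$\mathcal G=\{(\lambda,g)\in X_*T\rtimes{\rm Gal}(E/L):\ \bar\lambda=\chi(g)\}.$$
It acts on $X_*T^{\rm ad}\otimes\mathbf R$ by $z\mapsto\lambda^{\rm ad}+gz$, permuting the alcoves. It contains the affine Weyl group $W_{\rm aff}=Q^\vee\rtimes W$, which maps trivially to $\Delta$.

The kernel of $\mathcal G\to{\rm Gal}(E/L)$ acts freely by translations. So the stabilizer $\Theta$ of a point, or of an alcove, injects into ${\rm Gal}(E/L)$. It is the graph of a cocycle lifting $\chi$. Thus, over the field $E^\Theta$, the class $\chi$ lifts to $X_*T$.

Let $\Theta_0$ be the stabilizer of one alcove, and $L'=E^{\Theta_0}$. Since $W_{\rm aff}$ is transitive on alcoves, $\Theta_0$ maps onto $\Delta$. Hence $L'$ and $L_0$ are linearly disjoint over $L$.

By goodness, $\chi(\sigma_i)$ has a lift $\lambda_i\in X_*T$ with $N_{\sigma_i}\lambda_i^{\rm ad}=0$. The cocycle condition gives $N_{\sigma_i}\bar\lambda_i=0$. So $(\lambda_i,\sigma_i)$ has finite order, and it fixes a point $z_i$. Let $\Theta_i$ be the stabilizer of $z_i$, and $K_i=E^{\Theta_i}$.

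The stabilizer of $z_i$ in $W_{\rm aff}$ is transitive on the alcoves whose closure contains $z_i$. Hence $\Theta_i$ contains an element $\sigma_i'$ which lifts $\rho_i$ and stabilizes an alcove. In ${\rm Gal}(E/L)$, this element is $W$-conjugate to an element of $\Theta_0$.

*Step 2. Writing $a$ as a product of norms.* Choose places $u_i$ of $E$ with Frobenius $\sigma_i'$, above distinct new places of $L$. Apply 1.3 e) to $K_iL_0/K_i$. We obtain a totally positive $b_i\in K_i^*$ with symbols $\rho_i$ at the chosen place above $w_i$ and $\rho_i^{-1}$ at $u_i$. The element
$$a'=a\Big/\prod_iN_{K_i/L}(b_i)$$
has symbol $\rho_i$ at $u_i$ and is a local norm elsewhere.

A $W$-conjugate of $u_i$ has its Frobenius element in $\Theta_0$. Moreover ${\rm Gal}(L'L_0/L')=\Delta$, and $\prod\rho_i$ is trivial in $\Delta^{\rm ab}$ by reciprocity. So 1.3 e) gives a totally positive $b'\in L'^*$ such that $a'/N_{L'/L}(b')$ is everywhere a local norm from $L_0$.

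By Lemma 1.4, $a$ is a product of a norm from $L_0$ and of norms of totally positive elements of $L'$ and the $K_i$. A norm from $L_0$ has zero cup product with $\chi$. Each other factor $N_{K/L}(b)$ contributes the image of ${\rm cor}_{K/L}(\tilde\chi\cup b)$, where $\tilde\chi\in H^1(K,X_*T)$ lifts $\chi$. These classes lie in $R^+(T_L)$. ∎

**4.6. Proposition.** *If $H$ is connected reductive and satisfies (C) with $Z$ its connected center, then $R^+(C)\subset B$.*

*Proof.* Let $\gamma\in R^+(C)$ be $\ell$-primary. Multiplication by $n_2$ on $C$ factors through $Z\to C$, so $n_2\gamma\in B$. We may therefore assume that $\ell\mid n_2$. Then all decomposition groups have cyclic Sylow $\ell$-subgroups. Fix $\xi$.

*Step 1. We make $\gamma$ trivial on $\Sigma_\ell$.* At $v\in\Sigma_\ell$, take $T,\sigma,J$ from 3.1 a) for $H_\xi$. Let $n'$ be the prime-to-$\ell$ part of $|\Omega|$. Corestriction from a Sylow subgroup is surjective on $\ell$-parts. So $\gamma_v$ is the class of $n'|J|y$ for some $y\in X_*C$ with $N_\sigma y=0$.

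Lift $y$ to $m\in M$. The element $n'\sum_{g\in J}gm$ maps into $\Omega_\ell^J$. Its image in $X_*C$ has orbit sum zero, because $J$ is normal. By goodness it has a representative $\lambda\in X_*T$ with $N_\sigma\lambda=0$.

Globalize $T$ and apply Lemma 4.3, with $\lambda$ above $v$ and $-\lambda$ at a place outside $\Sigma_\ell$ with Frobenius $\sigma$. Replace $(\xi,\gamma)$ by $(\xi+\theta,\gamma-\bar\theta)$. This kills $\gamma_v$ and leaves the other components in $\Sigma_\ell$ unchanged. The new $\gamma$ is still an $\ell$-primary element of $R^+(C)$.

*Step 2.* Write $\gamma=\partial p$, using (1) for $C$. At the places of $\Sigma_\ell$ and at infinity, $p$ comes from $S(k_v)$.

Take a resolution $1\to S'\to P'\to S\to1$ split by $L_0$, with $S'$ flasque and $P'$ induced [CTS1]. The defect of weak approximation for $S$ at these places is a quotient of $\prod_vH^1(k_v,S')$. This group has order prime to $\ell$, by 1.1 and restriction to Sylow subgroups. So a prime-to-$\ell$ multiple of $\gamma$ equals $\partial p'$, with $p'$ arbitrarily close to $1$ at these places.

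On a factor $R_{L/k}\mathbf G_m$ of $P$, the map $\partial$ has the form $a\mapsto{\rm cor}_{L/k}(\chi\cup a)$. Replacing $L$ by the fixed field of a Sylow $\ell$-subgroup of ${\rm Gal}(L_0/L)$ multiplies this class by an integer prime to $\ell$. By Lemma 4.5, a prime-to-$\ell$ multiple of $\gamma$ lies in $B$. Hence $\gamma\in B$. ∎

*Proof of Theorem 4.2.* For 2) we may assume that $H$ itself satisfies (C).

Suppose first that $Z$ is a torus. For 1), lift the given element to $\gamma\in H^1(k,C)$. By (2) we may take $\gamma$ trivial at the real places. Choose a maximal torus $T$ which is elliptic wherever $\gamma_v\ne0$, and at one more finite place. By 1.3 d), the obstruction in $H^2(k,T\cap H^{\rm ss})$ vanishes, so $\gamma$ lifts to $H^1(k,T)$. Adding an element of $RH^1(k,T)$ makes the lift trivial at the real places, without changing its image in $H^1(k,S)$.

For 2), we have $\bar\eta-\bar\xi\in R^+(C)$. By Proposition 4.6 we may assume $\bar\eta=\bar\xi$, and by twisting that $\xi$ is trivial. If $\mathcal E$ is a torsor of class $\eta$, then $\mathcal E/H^{\rm ss}\simeq C$. By real approximation, some $k$-fiber of $\mathcal E\to C$ has points at all real places. Apply Proposition 4.4 to this $H^{\rm ss}$-torsor.

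In general, choose by (1) an exact sequence $1\to Z\to Z_1\to P_1\to1$, with $Z_1$ a torus and $P_1$ induced. Put $H_1=(H\times Z_1)/Z$. This is a connected reductive group with $H_1/H=P_1$, and with the same $n_1,n_2,L_0$ as $H$. An extension of induced tori is induced, so the torus $S$ for $H_1$ also serves for $H$.

For an $H_1$-torsor $\mathcal E$, the $k$-fibers of $\mathcal E\to\mathcal E/H\simeq P_1$ are the $H$-torsors inducing it. Thus 1) follows by real approximation in $P_1$.

Since $P_1$-torsors over $\mathcal O_k$ are trivial, any chain defining $\approx$ for $H_1$ lifts to $H$, with prescribed starting point. For 2) we may thus assume that $\xi$ and $\eta$ induce the same $H_1$-torsor. After twisting, they are the fibers of $H_1\to P_1$ over $1$ and some $p$. By real approximation for $H_1$, we may take $p$ totally positive. Lemma 4.1 1) gives $\xi\approx\eta$. ∎

## 5. The main theorem and applications

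Let $G$ be a connected linear $k$-group such that $G^{\rm red}=\tilde G\times P_0$, with $P_0$ induced. We shall see that every homogeneous space of a connected linear group is homogeneous under such a group.

Let $H$ be a closed $k$-subgroup with $H^{\rm red}$ admissible, and put $X=G/H$. Let $S$ be given by (1) for $(H^{\rm red})^{\rm mult}$. A point $x\in X(k)$ has a class $\xi_x\in H^1(k,H)$, hence a class in $H^1(k,S)$. By 1.1, the latter depends only on the R-class of $x$.

The total space of the $S$-torsor $(G\times S)/H\to X$ has trivial geometric Picard group and a permutation module of units. So this torsor is a flasque quasi-resolution in the sense of [P]. Consequently $X$ determines $S$ up to induced factors. In the situation of Theorem A, $S$ is the Néron–Severi torus up to such factors [CTK].

**5.1. Theorem.** 1) *For every smooth $k$-variety $X'$ containing $X$ as a dense open subset, the natural maps*
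$$X(k)/R\longrightarrow X'(k)/R\longrightarrow H^1(k,S)$$
*are bijective.*

2) *Two points of $X(k)$ are R-equivalent over every completion of $k$ if and only if their classes differ by an element of $\text{Ш}^1(k,S)$.*

We need two more lemmas, in which we assume $H=H^{\rm red}$.

**5.2. Lemma.** *Let $\mathcal E$ be an $H$-torsor over an open set $U\subset\mathbf P^1_k$ containing $0,\infty$, with $[\mathcal E_0]=\xi_x$. Suppose that $\mathcal E_t$ has trivial image in $H^1(k_v,G)$ for all real $v$ and all positive $t\in U(k_v)$. Then $[\mathcal E_\infty]=\xi_{x'}$ for some $x'\in X(k)$, and every such $x'$ is R-equivalent to $x$.*

*Proof.* Apply Proposition 2.1 to the induced $\tilde G$-torsor. Torsors under $P_0$ and under unipotent groups are trivial near $\{0,\infty\}$. So, after the substitution, the induced $G$-torsor is trivial on an open set $U'$ containing $0,\infty$. A trivialization gives a morphism $U'\to X$ whose values at $0$ and $\infty$ have classes $[\mathcal E_0]$ and $[\mathcal E_\infty]$. Points with the same class lie in one $G(k)$-orbit, and so are R-equivalent by Theorem 1.2. ∎

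**5.3. Lemma.** *For $x,y\in X(k)$ there is $x'$, R-equivalent to $x$, such that $\xi_{x'}$ and $\xi_y$ agree at all real places.*

*Proof.* We correct one real place $v$ without changing the others. Take $x$ as base point, and write its stabilizer as $H=H^{\rm ss}Z$. Let $A$ be the inverse image in $H$ of a maximal $k$-torus of $H/Z$ which is fundamental at $v$. Then $A$ is of multiplicative type, and $(\xi_y)_v$ comes from $H^1(k_v,A)$ by 1.3 b).

Take the sequence $1\to A\to S_A\to P\to1$ of (1). Then $(\xi_y)_v$ comes from $\partial\epsilon$ for some $\epsilon\in P(k_v)$. Only the connected component of $\epsilon$ matters. We may therefore take $\epsilon=\lambda(-1)$, where $\lambda$ is a cocharacter of $P$ defined over a finite extension $L$ of $k$ inside $k_v$.

Choose $a\in L$ negative under $L\subset k_v$ and positive at the other real places of $L$. Put
$$p(t)=N_{L/k}\,\lambda\!\left(\frac{1+at}{1+t}\right).$$
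For $t\ge0$ in its domain, $p(t)$ lies in the identity component at every real place other than $v$. At $v$ it lies in the component of $1$ or of $\epsilon$, and in the latter for $t=\infty$. Both components give the trivial class in $H^1(k_v,G)$. Apply Lemma 5.2 to the $H$-torsor induced by $p^*S_A$. ∎

*Proof of Theorem 5.1.* 1) We first treat $X'=X$. If $H_0$ is a Levi subgroup of $H$, then $G/H_0\to X$ is surjective on $k$-points. So we may assume that $H=H^{\rm red}$.

A class in $H^1(k,H)$ which is trivial at the real places dies in $H^1(k,G)$, by the Hasse principle. Surjectivity therefore follows from Theorem 4.2 1).

Let $x,y$ have the same class in $H^1(k,S)$. By Lemma 5.3 we may assume that $\xi_x$ and $\xi_y$ agree at the real places. Then $\xi_x\approx\xi_y$ by Theorem 4.2 2). The real classes are constant along the chain, so Lemma 5.2 applies to each link. Hence $x$ and $y$ are R-equivalent.

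For general $X'$, the $S$-torsor extends to $X'$ by 1.1, and this defines the second map. It remains to show that each $y\in X'(k)$ lies on a rational curve meeting $X$. By smoothness, $y$ is the specialization of some $\hat y\in X(k((u)))$.

For a reductive $k$-group, connected or not, restriction from $k[u,u^{-1}]$ to $k((u))$ is bijective on classes of torsors [CGP]. Unipotent radicals do not affect these sets. Applying this to $H$ and $G$ gives $\hat y=g\,x(u)$, with $x(u)\in X(k[u,u^{-1}])$ and $g\in G(k((u)))$.

Gluing trivial torsors by $g$ and using [RR], we can write $g=g_1g_2$, with $g_1\in G(k[[u]])$, $g_1(0)=1$ and $g_2\in G(k[u,u^{-1}])$. The group $G$ has a unirational parametrization which is smooth at a $k$-point above $1$. Hence $g_1$ is a $u$-adic limit of elements of $G(k(u))$. So $\hat y$ is a limit of points of $X(k(u))$, and a sufficiently close one specializes to $y$.

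2) Necessity is clear. Conversely, if the difference of the classes vanishes over $k_v$, it vanishes over a finite extension $k'$ of $k$ inside $k_v$. By 1) over $k'$, the points are R-equivalent over $k'$, hence over $k_v$. ∎

*Proof of Theorems A and B.* Now let $G$ be any connected linear $k$-group, with unipotent radical $G^u$. Choose a Levi subgroup $G_1$ of $G$ containing a Levi subgroup of $H$. Let $P_0$ be an induced torus mapping onto the connected center of $G_1$, with the same splitting field. The map
$$G'=G^u\rtimes(\tilde G\times P_0)\to G$$
is surjective, and its kernel $Z_0$ is central and of multiplicative type. Let $H'$ be the inverse image of $H$, so that $X=G'/H'$. We check that $H'^{\rm red}$ is admissible.

In Theorem A, take for $Z$ the product of $Z_0$ and the connected center of $(H'^{\rm red})^\circ$. Both are split by $L_0$. The integers $n_1,n_2$ divide the order of the center of $\tilde H$. So (C) holds.

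In Theorem B we have $Z_0\cap\tilde G=1$. In case 1, the commutators of $H'^{\rm red}$ lie in this intersection. So $H'^{\rm red}$ is of multiplicative type, and $n_1=n_2=1$.

In cases 2 and 3 we have $H'=H\times Z_0$, and $Z_0$ is admissible. An absolutely almost simple group is inner over an extension whose Galois group embeds in $S_3$, so it satisfies (C). A tamely ramified decomposition group above $\ell$ has cyclic Sylow $\ell$-subgroups, so (C) also holds for $H$ in case 3. Finally, $G^{\rm tor}=P_0/Z_0$ gives the same torus $S$ as $X$. Theorem 5.1, applied to both spaces, shows that $X(k)/R\to G^{\rm tor}(k)/R$ is bijective. ∎

**5.4. Corollary.** *Let $H$ be as in case 2 or 3 of Theorem B. Then $(G/H)(k)/R$ is a single point for every simply connected semisimple $G\supset H$. Any two $H$-torsors over $k$ are joined by a chain of $H$-torsors over open subsets of $\mathbf P^1_k$.*

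*Proof.* Here $G^{\rm tor}=1$. For the second assertion take $G={\rm SL}_n$. ∎

**5.5. Corollary.** *Let $H\subset G$ be arbitrary connected linear $k$-groups, with reductive parts inner over a finite Galois extension $L_0$. There is a finite extension $k'/k$, linearly disjoint from $L_0$, such that $(G/H)(K)/R\simeq H^1(K,S)$ for every number field $K\supset k'$.*

*Proof.* Choose $k'$ by weak approximation and Krasner's lemma. We require its completions above each place ramified in $L_0$ to contain the completion of $L_0$. We also require it to be totally ramified at one place unramified in $L_0$. Then $KL_0/K$ is unramified at all finite places, and Theorem A applies. ∎

## 6. Remarks and a conjecture

**6.1.** The statement one would like to have is the following.

**Conjecture.** *Theorem A holds without the hypothesis on decomposition groups.*

We have neither proved nor disproved it. Surjectivity, Section 2 and Lemmas 5.2 and 5.3 do not use (C). Only Theorem 4.2 2) would have to be extended.

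**6.2.** Proposition 3.1 c) cannot be extended to all ramified extensions. The group $\mathbf Z/4\rtimes\mathbf Z/4=\langle\iota\rangle\rtimes\langle\phi\rangle$ is a Galois group over $\mathbf Q_3$. Its element $\iota^2\phi^2$ generates a maximal cyclic subgroup, and every lift of it is killed by all quadratic characters of $\Gamma_{\mathbf Q_3}$. Such a lift acts trivially on the cocharacters of every maximal torus of a form of ${\rm PGL}_2$. We therefore expect that the conjecture requires families of torsors which do not reduce to a constant torus.
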